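\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Th}{\mathcal{T}_h}
\newcommand{\Ih}{\mathcal{I}_h}
\newcommand{\Bh}{\mathcal{B}_h}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\bp}{\boldsymbol{\phi}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\bdiv}{\mathbf{div}}
\DeclareMathOperator{\bcurl}{\mathbf{curl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\as}{as}

\title{A Piecewise Linear Stress Method for Plane Elasticity Problems
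on Generic Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hellinger--Reissner formulation of plane elasticity is discretized with the
simplest conforming pair: symmetric piecewise linear stresses and piecewise
constant displacements, without enrichment, macroelements or stabilization. We
prove that a quasi-uniform triangulation becomes uniformly stable for this pair
once its interior vertices are suitably moved, by any prescribed small fraction of
the mesh size. The only other requirement is that no interior edge join two
boundary vertices. The stresses then converge with order two, uniformly up to the
incompressible limit. The analysis also gives optimal approximation by $C^1$ cubic
splines on the same meshes, and a stability result for the quadratic
Scott--Vogelius element.
\end{abstract}

\section{Introduction}

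A conforming approximation of the Hellinger--Reissner principle needs stresses
that are symmetric and have continuous tractions. Stable spaces with both
properties have been obtained in three ways. One may use polynomials of high
degree: on general triangulations, the elements of Arnold and Winther \cite{AW} and
of Hu and Zhang \cite{HZ} start from cubics. One may split every triangle, as
Johnson and Mercier did \cite{JM}; see \cite{CH} for recent developments. Or one
may give up explicit shape functions. This is the route of Artioli, de Miranda,
Lovadina and Patruno \cite{ADLP}, whose first order Virtual Element Method has
three stress unknowns per edge and a stabilized bilinear form.

All these constructions avoid the most obvious candidate, the space of \emph{all}
symmetric piecewise linear stresses with continuous tractions, paired with
piecewise constant displacements. No lower degree is possible, because conforming
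piecewise constant stresses are divergence-free. The linear space has a long
history in equilibrium models \cite{FdV} and in limit analysis \cite{Sloan}, and it
is known for its spurious kinematic modes. To our knowledge, its stability has been
proved only on special grids, such as split ones \cite{JM,GWX}, or after adding
jump terms to the formulation \cite{CHH}.

The difficulty is that the divergence-free fields in this space are the Airy
stresses of $C^1$ cubic splines. Even the unique solvability of the discrete
problem amounts to Strang's conjecture \cite{Strang} on the dimension of that
spline space. Billera \cite{Billera} and Whiteley \cite{Whiteley} proved the
conjecture for generic vertex positions. It has recently been disproved for special
positions \cite{WD,Potu}. Moreover, de Boor and H\"ollig \cite{dBH} showed that
$C^1$ cubics lose one order of accuracy on the uniform three-direction mesh. The
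generic theorem says that one global determinant does not vanish. It gives no
control of the inf-sup constant under refinement, and hence no convergence.

In this paper we show that \emph{the linear pair is uniformly stable and optimally
convergent after a small perturbation of the mesh}. The connectivity and the
boundary vertices are left unchanged. Each interior vertex moves by at most
$\delta$ times the local mesh size, where $\delta>0$ is as small as one wishes and
the constants depend on $\delta$. A suitable perturbation is found by a randomized
algorithm of linear expected cost. The method has asymptotically two stress
unknowns per edge, is locking-free, and approximates the stress with order two.

The main step is a \emph{local} version of the generic theorem: every vertex lies
in a patch of bounded size which, for generic positions, carries no spurious mode
at all. We select the patch by a pruning process, and we prove its rigidity by
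contracting edges while recording the extra constraints that each contraction
leaves behind. Edge contraction as a tool for generic rank is due to Whiteley
\cite{Whiteley}. The reduction to a Stokes pair is the one used in \cite{GWX}, and
the passage from patches to the whole mesh is in the spirit of Stenberg's
macroelement technique \cite{Stenberg}. The Lov\'asz Local Lemma was used to
perturb meshes, for a different purpose, in \cite{BDG}.

The paper is organized as follows. Section~\ref{s:problem} recalls the continuous
problem, and Section~\ref{s:method} describes the meshes and the scheme.
Section~\ref{s:analysis} contains the analysis. It leads to
Theorem~\ref{th:main} and to two consequences, for splines and for the Stokes
problem. Section~\ref{s:conclusions} lists what remains open.

We write $a\lesssim b$ when $a\le Cb$, with $C$ depending only on the domain, the
shear modulus and the constants in the mesh assumptions. The $L^2$ product is
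$(\cdot,\cdot)$, and $\|\cdot\|_r$, $|\cdot|_r$ are the norm and the seminorm of
$H^r$.

\section{The mixed elasticity problem}\label{s:problem}

Let $\Omega\subset\R^2$ be a simply connected Lipschitz polygon, occupied by a
clamped isotropic body with Lam\'e constants $\mu>0$ and $\lambda\ge0$. Let
$\Sigma$ be the space of symmetric tensor fields in $H(\bdiv;\Omega)$, with its
graph norm, and let $U=L^2(\Omega)^2$. For $\bff\in U$, we seek
$(\bs,\bu)\in\Sigma\times U$ such that
\begin{equation}\label{eq:cont}
\left\{
\begin{aligned}
&a(\bs,\bt)+(\bdiv\bt,\bu)=0 &&\forall\bt\in\Sigma,\\
&(\bdiv\bs,\bv)=-(\bff,\bv) &&\forall\bv\in U,
\end{aligned}
\right.
\end{equation}
where
\[
a(\bs,\bt)=\frac1{2\mu}(\dev\bs,\dev\bt)+\frac1{4(\lambda+\mu)}(\tr\bs,\tr\bt).
\]
Two classical facts will be used, see \cite{BBF}. First, uniformly in $\lambda$,
\begin{equation}\label{eq:devdiv}
\|\bt\|_0^2\lesssim a(\bt,\bt)\qquad
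\text{if }\bt\in\Sigma,\quad \bdiv\bt=\mathbf 0,\quad \int_\Omega\tr\bt=0 .
\end{equation}
Second, every $g\in L^2(\Omega)$ is the divergence of some $\bp\in H^1(\Omega)^2$
with $\|\bp\|_1\lesssim\|g\|_0$.

\section{The discrete method}\label{s:method}

Let $\Th$ be a conforming triangulation of $\Omega$ with mesh size $h$ and more
than one triangle. The position of a vertex $z$ is $x_z$. Distances between
vertices are always graph distances, and $B_r(o)$ is the set of vertices at
distance at most $r$ from $o$. A \emph{cycle} is a simple closed path of edges. It
\emph{encloses} the vertices lying strictly inside it. We assume that there are
constants $\theta_0,C_0,m>0$ such that:
\begin{itemize}
\item $\mathbf{(A1)}$ all angles are at least $\theta_0$;
\item $\mathbf{(A2)}$ for every $r\ge1$, each ball $B_r(o)$ contains at most
$C_0r^m$ vertices, and each cycle with $r$ edges encloses at most $C_0r^m$
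vertices;
\item $\mathbf{(A3)}$ no interior edge joins two boundary vertices.
\end{itemize}
Quasi-uniform meshes satisfy $\mathbf{(A2)}$ with $m=2$, since both sets lie in a
disk of radius $rh$. As $\mathbf{(A2)}$ only involves the connectivity, it also
holds for graded meshes obtained by deforming quasi-uniform ones. Assumption
$\mathbf{(A3)}$ can be enforced by bisecting the offending edges.

\subsection{The spaces and the scheme}

We set
\[
\Sigma_h=\{\bt\in\Sigma:\ \bt_{|T}\text{ is affine for all }T\in\Th\},\qquad
U_h=\{\bv\in U:\ \bv_{|T}\text{ is constant for all }T\in\Th\},
\]
and we denote by $P_0$ the $L^2$ projection onto piecewise constants. The method
is the plain Galerkin scheme: find $(\bs_h,\bu_h)\in\Sigma_h\times U_h$ such that
\begin{equation}\label{eq:disc}
\left\{
\begin{aligned}
&a(\bs_h,\bt_h)+(\bdiv\bt_h,\bu_h)=0 &&\forall\bt_h\in\Sigma_h,\\
&(\bdiv\bs_h,\bv_h)=-(\bff,\bv_h) &&\forall\bv_h\in U_h .
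\end{aligned}
\right.
\end{equation}
No basis of $\Sigma_h$ is needed, because the continuity of the tractions can be
imposed by hybridization, as in \cite{GWX}.

\subsection{The perturbed meshes}

Let $h_z$ be the length of the shortest edge at $z$. A
\emph{$\delta$-perturbation} of $\Th$ is obtained by replacing, for each interior
vertex $z$,
\[
x_z\ \longmapsto\ x_z+\delta h_z\xi_z,\qquad \xi_z\in\R^2,\quad |\xi_z|\le1 .
\]
There is $\delta_0=\delta_0(\theta_0)>0$ such that, for $\delta\le\delta_0$, the
result is always a triangulation of $\Omega$ with angles at least $\theta_0/2$.
Probabilities, and the words ``almost every'', refer to independent and uniformly
distributed $\xi_z$.

Theorem~\ref{th:main} will show that, for each $\delta\in(0,\delta_0]$, there is a
$\delta$-perturbation on which
\[
\|\bs-\bs_h\|_0+\|P_0\bu-\bu_h\|_0\le C_\delta\,h^2|\bs|_2 ,
\]
with $C_\delta$ independent of $h$ and $\lambda$.

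\section{Stability and convergence analysis}\label{s:analysis}

Let $\Phi_h$ be the space of continuous piecewise quadratic vector fields, without
boundary conditions. Let $Q_h$ be the space of discontinuous piecewise linear
functions. Symmetric stresses will be built from non-symmetric ones by inverting
$\dv:\Phi_h\to Q_h$, and most of the work consists in doing this locally.

\subsection{The equations of the spurious modes}

Let $\ell_z$ be the hat function of the vertex $z$. For a set $S$ of vertices, let
$D(S)$ be the union of the triangles having a vertex in $S$. Let
$\Phi(S)\subset\Phi_h$ be spanned by the fields $\ell_z\ell_w\bc$, where $z\in S$,
$w$ is $z$ or a neighbour of $z$, and $\bc\in\R^2$.

We put $X_z=(1,x_z)\in\R^3$ and $[abc]=\det(X_a,X_b,X_c)$, which is twice a signed
area. Triangles are listed counterclockwise. If $zw$ is an interior edge, lying
between the triangles $(z,q,w)$ and $(z,w,p)$, we define
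\begin{equation}\label{eq:beta}
\beta_{zw}=\frac{[q\,w\,p]}{[z\,q\,w]\,[z\,w\,p]} .
\end{equation}
In general $\beta_{zw}\ne\beta_{wz}$. Given a set $Z$ of edges which contains the
boundary edges, we consider the following linear system. It has one unknown $s_e$
for each unoriented edge $e$ with an endpoint in $S$:
\begin{subequations}\label{eq:sys}
\begin{align}
&s_e=0 &&\text{for }e\in Z,\label{eq:Z}\\
&\sum_{e\subset T}s_e=0 &&\text{for each triangle $T$ with at least two vertices
in }S,\label{eq:T}\\
&\sum_{w}s_{zw}\,\beta_{zw}\,X_w=0 &&\text{for each }z\in S.\label{eq:V}
\end{align}
\end{subequations}
The last sum runs over the interior edges $zw$ at $z$. Unless stated otherwise,
$Z$ is just the set of boundary edges.

\begin{lem}\label{lem:modes}
Let $S$ be connected, and suppose that \eqref{eq:sys} has only the zero solution.
If $\omega\in Q_h$ satisfies $(\omega,\dv\bp)=0$ for all $\bp\in\Phi(S)$, then
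$\omega$ is constant on $D(S)$. The constant is zero if $S$ contains a boundary
vertex.
\end{lem}

\begin{proof}
Set $\omega_T^z=|T|^{-1}\int_T\omega\,\ell_z$. The function $\omega$ is constant on
$T$ if and only if these three moments coincide. On $T=(z,w,p)$, the vector
$2|T|\nabla\ell_z$ is $x_p-x_w$ rotated by $\pi/2$.

Let $e=zw$, with $z\in S$, be the common edge of $T=(z,w,p)$ and $T'=(z,q,w)$.
Testing with $\ell_z\ell_w\bc$ gives
\[
(\omega_T^z-\omega_{T'}^z)X_z+(\omega_{T'}^w-\omega_T^w)X_w
+(\omega_T^w-\omega_T^z)X_p+(\omega_{T'}^z-\omega_{T'}^w)X_q=0,
\]
where the first component holds trivially. Up to a factor, the only relation among
these four vectors is $[wpq]X_z-[zpq]X_w+[zwq]X_p-[zwp]X_q=0$. Hence there is a
number $s_e$ such that
\begin{equation}\label{eq:s}
s_e=2|T|(\omega_T^z-\omega_T^w)=2|T'|(\omega_{T'}^w-\omega_{T'}^z),\qquad
\omega_T^z-\omega_{T'}^z=s_e\,\beta_{zw}.
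\end{equation}
The first two expressions show that $s_e$ does not depend on the orientation of
$e$.

If $e=zw$ is a boundary edge of the triangle $T$ with third vertex $p$, the same
test gives $\omega_T^z(x_z-x_p)+\omega_T^w(x_p-x_w)=0$. Thus
$\omega_T^z=\omega_T^w=0$, and we set $s_e=0$.

In all cases, $s_e/(2|T|)$ is the drop of the moments of $T$ along $e$, travelled
counterclockwise. Summing around $T$ yields \eqref{eq:T}. Testing with
$\ell_z^2\bc$ gives
\[
\sum_{T=(z,w,p)}\omega_T^z\,(X_p-X_w)=0 .
\]
The coefficient of $X_w$ in this sum is $-s_{zw}\beta_{zw}$ if $zw$ is an interior
edge, and zero otherwise. This is \eqref{eq:V}.

Therefore $s=0$. By \eqref{eq:s}, $\omega$ is constant on the triangles around each
$z\in S$, and it vanishes there if $z$ is on the boundary. Since $S$ is connected,
the claim follows.
\end{proof}

\begin{remark}
On the uniform three-direction mesh all the $\beta_{zw}$ are equal. Assign to the
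three directions three numbers with zero sum. This solves \eqref{eq:sys} for every
set $S$ of interior vertices, however large. So the hypothesis of
Lemma~\ref{lem:modes} depends on the positions, in agreement with \cite{dBH}.
\end{remark}

\subsection{A contraction lemma}

In this subsection and in the next one, $K$ is an abstract oriented triangulation
of a disk satisfying $\mathbf{(A3)}$. Its boundary vertices have fixed, pairwise
distinct positions. The positions of the interior vertices are variables, and they
need not define an embedding. If $a,b,c$ are distinct and one of them is interior,
then $[abc]$ is a nonzero polynomial. This applies to every triangle of $K$.

We call $(K,S,Z)$ \emph{rigid} if \eqref{eq:sys} has only the zero solution for
some positions with no degenerate triangle. The coefficients of \eqref{eq:sys} are
rational functions. Hence the same is then true for \emph{generic} positions, that
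is, outside the zero set of a nonzero polynomial.

Let $z,w\in S$ be adjacent interior vertices, and let $(z,w,a)$ and $(z,b,w)$ be
the triangles on $zw$. We say that $zw$ is \emph{contractible} if $a$ and $b$ are
the only common neighbours of $z$ and $w$. Equivalently, every $3$-cycle through
$zw$ is a triangle of $K$. Merging $w$ into $z$ then gives a triangulation $K'$
with the same boundary, which still satisfies $\mathbf{(A3)}$. We let
$S'=S\setminus\{w\}$, and we let $Z'$ consist of the images of the edges in
$Z\setminus\{zw\}$, \emph{together with the two edges $za$ and $zb$}.

\begin{lem}\label{lem:contract}
If $(K',S',Z')$ is rigid, then $(K,S,Z)$ is rigid.
\end{lem}

\begin{proof}
Fix generic positions for $K'$. Then its triangles are nondegenerate, its system
has only the zero solution, and $[bza]\neq0$. Put $x_w=x_z+td$, with $d$ parallel
neither to $x_a-x_z$ nor to $x_b-x_z$. For small $t\neq0$ no triangle of $K$ is
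degenerate, and
\[
\alpha=[zwa],\qquad \alpha'=[zbw]
\]
are fixed nonzero multiples of $t$. From \eqref{eq:beta} we get, as $t\to0$,
\begin{equation}\label{eq:asym}
\alpha\beta_{za},\ \alpha\beta_{wa},\ \alpha'\beta_{zb},\ \alpha'\beta_{wb}\to1,
\qquad
\alpha\alpha'\beta_{zw}\to[bza],\qquad \alpha\alpha'\beta_{wz}\to-[bza].
\end{equation}
The coefficients $\beta_{az},\beta_{aw},\beta_{bz},\beta_{bw}$ stay bounded,
because their numerators contain both $z$ and $w$ and are therefore $O(t)$. Every
other coefficient converges to the corresponding coefficient of $K'$.

Suppose that $(K,S,Z)$ is not rigid. For each small $t\neq 0$ there is then a
solution with $\max_e|s_e|=1$. Along a subsequence $t\to0$, these solutions
converge to some $s'$.

In equation \eqref{eq:V} at $z$, all terms are bounded, except possibly those of
$a$, $w$ and $b$. The vectors $X_a,X_w,X_b$ are uniformly independent, so these
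three terms are bounded too. The same argument applies at $w$. By \eqref{eq:asym},
\begin{equation}\label{eq:small}
s_{za},\ s_{wa},\ s_{zb},\ s_{wb}=O(t),\qquad s_{zw}=O(t^2).
\end{equation}
Thus $s'$ can be regarded as a function on the edges of $K'$. It has maximum
modulus one and it vanishes on $Z'$. It satisfies \eqref{eq:T}, and also
\eqref{eq:V} at every vertex of $S'$ other than $z$. For $a$ and $b$, when they
belong to $S$, this uses \eqref{eq:small} and the boundedness noted above.

It remains to check \eqref{eq:V} at the merged vertex. Add the equations at $z$ and
at $w$. By \eqref{eq:asym}, \eqref{eq:small} and \eqref{eq:T} on $(z,w,a)$, the
coefficient of $X_a$ is
\[
s_{za}\beta_{za}+s_{wa}\beta_{wa}
=\frac{s_{za}+s_{wa}}{\alpha}+o(1)=-\frac{s_{zw}}{\alpha}+o(1)\ \longrightarrow\ 0 .
\]
Likewise, the coefficient of $X_b$ tends to zero. Moreover
$s_{zw}(\beta_{zw}X_w+\beta_{wz}X_z)\to0$, by \eqref{eq:asym} and \eqref{eq:small}.
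The remaining terms converge to the left-hand side of \eqref{eq:V} for $K'$. So
$s'$ is a nonzero solution for $(K',S',Z')$, which is a contradiction.
\end{proof}

\subsection{Proving the {\em rigidity} of suitable patches}

A vertex is \emph{exposed} if no $3$-cycle encloses it. Boundary vertices are
exposed. We first select a dense set of well-behaved vertices.

\begin{lem}\label{lem:net}
Under $\mathbf{(A2)}$, there are a set $A$ of vertices and a number
$\rho=\rho(C_0,m)$ with the following properties. The vertices of $A$ are exposed,
pairwise non-adjacent, have at least five neighbours, and are neither on the
boundary nor adjacent to it. Every vertex is at distance at most $\rho-1$ from $A$
or from the boundary.
\end{lem}

\begin{proof}
Let $A$ be a maximal set of pairwise non-adjacent vertices, among those having the
other listed properties. Deleting all non-exposed vertices leaves a triangulation
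$K^\flat$. By $\mathbf{(A2)}$, every vertex is at bounded distance from the three
corners of some triangle of $K^\flat$. Suppose that none of these corners is on the
boundary or adjacent to it.

Each corner has at least four neighbours in $K^\flat$, since otherwise its
neighbours would enclose it. If all three had exactly four, the apexes of the three
adjacent triangles would be distinct and pairwise adjacent. They would then form a
$3$-cycle enclosing the corners, which is impossible. So one corner has at least
five neighbours. By maximality, it belongs to $A$ or is adjacent to $A$.
\end{proof}

We call a connected set $S$ of vertices a \emph{core} if it has the following two
properties.
\begin{itemize}
\item $\mathbf{(C1)}$ An interior vertex in $S\setminus A$ has at most two
neighbours outside $S$. A vertex in $S\cap A$ has at most three. A boundary vertex
in $S$ has at most one interior neighbour outside $S$.
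\item $\mathbf{(C2)}$ A cycle with at most one vertex outside $S$ encloses only
vertices of $S$.
\end{itemize}
For example, in a three-direction mesh, a hexagonal block of vertices is a core if
its six corners are in $A$.

\begin{prop}\label{pr:rigid}
If $S$ is a core and $Z$ is the set of boundary edges, then $(K,S,Z)$ is rigid.
\end{prop}

\begin{proof}
Call \emph{pins} the vertices of $S$ that have three consecutive neighbours outside
$S$ and are interior. By $\mathbf{(C1)}$, they belong to $A$ and have no other
neighbour outside $S$. Let $S_0$ be the set of interior vertices of $S$ that are
not pins.

\emph{Step 1: contraction.} We claim that
\begin{equation}\label{eq:nopocket}
\text{a cycle with at most one vertex outside $S_0$ encloses only vertices of $S_0$.}
\end{equation}
Indeed, by $\mathbf{(C2)}$ the enclosed vertices are in $S$, and they are interior.
If one of them were a pin, its three neighbours outside $S$ would all lie on the
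cycle, which is impossible. Property \eqref{eq:nopocket} survives the contraction
of an edge $zw$ with $z,w\in S_0$. In fact, a cycle of the new triangulation lifts
to a cycle of the old one, if necessary by inserting $zw$, and the lift encloses
the same vertices, apart possibly from $z$ and $w$.

If some edge has both ends in $S_0$, then some such edge is contractible.
Otherwise, there are $3$-cycles that are not triangles and have two vertices $z,w$
in $S_0$. Choose one enclosing as few vertices as possible. Let $y$ be the third
vertex of the triangle on $zw$ inside it. Then $y$ is enclosed, so $y\in S_0$. Any
$3$-cycle through $zy$ encloses fewer vertices than the chosen one, and must
therefore be a triangle. Hence $zy$ is contractible after all.

We can thus contract edges until each connected component of $S_0$ is a single
vertex. Let $(K^*,S^*,Z^*)$ be the result. Two edges are identified only when they
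are the sides of a collapsed triangle, and the merged edge is then added to $Z$.
Consequently:
\begin{equation}\label{eq:thick}
\begin{gathered}
\text{if a triangle of $K$ has vertices $z,y\in S_0$ and $a\notin S_0$,}\\
\text{then the image of the edge $za$ belongs to $Z^*$.}
\end{gathered}
\end{equation}
By Lemma~\ref{lem:contract}, it suffices to show that a solution $s$ for
$(K^*,S^*,Z^*)$ vanishes, for generic positions. We will use the following
observation. If at most three unknowns in an equation \eqref{eq:V} are not yet
known to vanish, and their edges lead to interior vertices, then they vanish too.
Indeed, the corresponding $\beta_{zw}$ are nonzero and the $X_w$ are independent.

\emph{Step 2: the pins.} A pin has at least five neighbours in $K$, all of them
interior and none of them a pin. Three consecutive ones are outside $S$. The others
form a path in $S_0$ with at least two vertices. In $K^*$ this path is a single
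vertex, joined to the pin by an edge of $Z^*$, by \eqref{eq:thick}. Three unknowns
remain. So $s$ vanishes on all edges at the pin.

\emph{Step 3: the boundary vertices of $S$.} By $\mathbf{(A3)}$, the interior edges
at such a vertex lead to a path of interior vertices. This path contains no pin,
and at most one vertex outside $S$. So it has at most three vertices in $K^*$.
Hence $s$ vanishes on all edges at that boundary vertex.

\emph{Step 4: the remaining edges.} Each of them is the image of an edge $za$ with
$z\in S_0$ and $a\notin S$. Since $z$ is not a pin, one of the two triangles on
$za$ has its third vertex $y$ in $S$. If $y\in S_0$, the unknown vanishes by
\eqref{eq:thick}. Otherwise $y$ is a pin or a boundary vertex. The triangle then
survives in $K^*$, and $s$ vanishes on its two edges at $y$. By \eqref{eq:T}, it
vanishes on the third edge as well.
\end{proof}

\subsection{Existence of cores of bounded size}

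\begin{prop}\label{pr:core}
Assume $\mathbf{(A2)}$ and $\mathbf{(A3)}$. There is $R=R(C_0,m)$ such that every
vertex $o$ belongs to a core $S_o$ which is contained in $B_R(o)$, together with
all its neighbours.
\end{prop}

\begin{proof}
In this proof $|\cdot|$ denotes cardinality. No vertex has more than $C_0$
neighbours.

\emph{Step 1: pruning.} Start from $S=B_{R_0}(o)$, with $R_0$ to be chosen. As long
as some vertex of $S$ violates $\mathbf{(C1)}$, remove it. We show that $o$ is not
removed, if $R_0$ is large enough.

Suppose that it is. Let $Y_r$ be the set of removed vertices in $B_r(o)$, so that
$|Y_0|=1$. Fix $r<R_0$ and split $Y=Y_r$ into its interior part $Y^\circ$ and its
boundary part $Y^\partial$. Let $E$ be the number of edges with both ends in $Y$,
and let $E_\partial$ be the number of boundary edges among them.

When a vertex is removed, charge to it the interior edges that join it to vertices
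already outside $S$. No edge is charged twice. An interior vertex receives at least
three edges, a vertex of $A$ at least four, and a boundary vertex at least two. The
edges charged to $Y$ have their other end in $Y_{r+1}$. Hence
\begin{equation}\label{eq:charge}
3|Y^\circ|+2|Y^\partial|+|Y\cap A|\le E-E_\partial+C_0|Y_{r+1}\setminus Y_r| .
\end{equation}

Join a new vertex $\infty$ to all the boundary vertices. This gives a triangulation
$\widehat K$ of the sphere. Let $G$ be the subgraph induced by $Y\cup\{\infty\}$.
It has $n=|Y|+1$ vertices and $n'=E+|Y^\partial|$ edges, and \eqref{eq:charge}
becomes
\begin{equation}\label{eq:charge2}
(3n-3-n')+|Y\cap A|+E_\partial\le C_0|Y_{r+1}\setminus Y_r| .
\end{equation}
We claim that, with $C_1=C_1(C_0,m)$,
\begin{equation}\label{eq:growth}
|Y_r|\le C_1|Y_{r+1}\setminus Y_r| .
\end{equation}
If $|Y|\le2$, this is clear, since $3n-3-n'\ge2$.

Let $|Y|\ge3$. Suppose that the boundary of a face $f$ of $G$ has length $l_f$, has
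$c_f$ connected components and contains $k_f$ vertices. Euler's formula gives
\[
3n-6-n'=\sum_f(l_f+3c_f-6).
\]
Each term is at least $\max(k_f-3,0)$. Indeed, $l_f\ge\max(k_f,3)$ if $c_f=1$, and
$l_f\ge k_f-c_f$ in general. Let $W$ be the set of vertices of $Y$ lying on a face
with $k_f\ge4$. We obtain
\begin{equation}\label{eq:euler}
3n-3-n'\ge |W|/4 .
\end{equation}

Next, every $y\in Y$ is within distance $\rho$ of a vertex of $W$, or of a vertex
of $Y\cap A$, or of an end of a boundary edge of $G$. To see this, suppose that the
last two alternatives fail. By Lemma~\ref{lem:net}, there is then an exposed vertex
$c\notin Y$ within distance $\rho$ of $y$. It lies in a face $f$ of $G$. On a
shortest path from $y$ to $c$, the last vertex belonging to $Y$ is on the boundary
of $f$. So it suffices to show that $k_f\ge4$.

If $k_f\le3$, the vertices of $f$ separate $c$ from the other vertices of $G$ in
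$\widehat K$, and there are such other vertices because $n\ge4$. In a triangulation
of the sphere, a separating set of at most three vertices is a $3$-cycle which is
not a triangle, and it separates only its two sides. By $\mathbf{(A3)}$ this cycle
does not pass through $\infty$. Hence $c$ and $\infty$ are on opposite sides, and
$c$ is not exposed. This contradiction shows that $k_f\ge4$.

By $\mathbf{(A2)}$ it follows that
$|Y|\le C_0\rho^m(|W|+|Y\cap A|+2E_\partial)$. Together with \eqref{eq:charge2} and
\eqref{eq:euler}, this proves \eqref{eq:growth}. Iterating \eqref{eq:growth}, we
get
\[
(1+1/C_1)^{R_0}\le|Y_{R_0}|\le C_0R_0^m ,
\]
which is false for a suitable $R_0=R_0(C_0,m)$. So $o$ is not removed. We replace
$S$ by the connected component containing $o$, which still satisfies
$\mathbf{(C1)}$.

\emph{Step 2: filling.} As long as some cycle violates $\mathbf{(C2)}$, add to $S$
all the vertices that it encloses. Each new vertex has at most one neighbour
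outside the enlarged set. So $\mathbf{(C1)}$ is preserved, and $S$ remains
connected. The process ends with a core.

To bound its size, let $F$ be the closed plane set formed by the graph induced by
$B_{R_0+1}(o)$ and by the bounded faces of this graph. The complement of $F$ is
connected, and every edge with both ends in $F$ lies in $F$. Hence a cycle with
vertices in $F$ encloses only vertices in $F$. By induction, $S$ and its neighbours
stay in $F$.

The number of bounded faces is at most $2|B_{R_0+1}(o)|$, and each lies inside a
cycle with vertices in $B_{R_0+1}(o)$. By $\mathbf{(A2)}$, the number of vertices
in $F$ is bounded in terms of $C_0$ and $m$. Since $S$ is connected, the claim
follows.
\end{proof}

\subsection{Proving the local {\em inf-sup} conditions}

The cores $S_o$ depend only on the connectivity, so they serve for all the
perturbations of $\Th$. On a perturbed mesh, let $Q_o$ be the space of functions in
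$Q_h$ supported in $D(S_o)$. If $S_o$ contains no boundary vertex, we also require
that they have zero mean. Then $\dv\Phi(S_o)\subset Q_o$. We define
\[
\gamma_o=\inf_{\omega\in Q_o}\ \sup_{\bp\in\Phi(S_o)}
\frac{(\omega,\dv\bp)}{\|\omega\|_0\,\big(|\bp|_1^2+h_o^{-2}\|\bp\|_0^2\big)^{1/2}},
\qquad \gamma=\min_o\gamma_o .
\]
Each $\gamma_o$ is a singular value of a matrix of bounded size. It is invariant
under translations and dilations. It depends continuously on the vertices of
$D(S_o)$, as long as the triangles do not degenerate.

We use the Lov\'asz Local Lemma in the following form \cite{MT}. Consider $N$
events determined by independent random variables. Suppose that each event shares
variables with at most $d\ge1$ others, and has probability at most
$1/(\mathrm e(d+1))$. Then some outcome avoids all the events. It is reached by
repeatedly resampling the variables of an event that occurs, and the expected
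number of resamplings is at most $N/d$.

\begin{prop}\label{pr:gamma}
Assume $\mathbf{(A1)}$--$\mathbf{(A3)}$ and let $0<\delta\le\delta_0$. Then
$\gamma>0$ for almost every $\delta$-perturbation. Moreover, there is
$\gamma_*=\gamma_*(\Omega,\theta_0,C_0,m,\delta)>0$ such that $\gamma\ge\gamma_*$
for some $\delta$-perturbation. It can be found with an expected number of local
computations proportional to the number of vertices.
\end{prop}

\begin{proof}
The first claim follows from Proposition~\ref{pr:rigid} and Lemma~\ref{lem:modes}.

Next we show that for every $\eta>0$ there is $\varepsilon>0$, depending only on
$\eta$ and on the listed data, such that
\begin{equation}\label{eq:prob}
\operatorname{Prob}(\gamma_o<\varepsilon)\le\eta\qquad\text{for every vertex }o .
\end{equation}
Otherwise there are meshes of $\Omega$, with the same constants, and vertices $o_j$
such that $\operatorname{Prob}(\gamma_{o_j}<1/j)>\eta$. Translate and dilate so
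that $x_{o_j}=0$ and $h_{o_j}=1$. By Proposition~\ref{pr:core}, we may pass to a
subsequence along which the patches $D(S_{o_j})$ have the same combinatorial type,
with the same core and the same boundary vertices and edges. By $\mathbf{(A1)}$, we
may also assume that the unperturbed positions converge, and that the lengths $h_z$
converge to positive limits.

The limit triangles are nondegenerate, and so are their perturbations. The limit
boundary vertices are pairwise distinct. Indeed, any path in $\overline\Omega$ from
$x_z$ to another vertex has length $\gtrsim h_z$, and in a Lipschitz domain the
inner distance is comparable to the Euclidean one.

As functions of the $\xi_z$, the $\gamma_{o_j}$ therefore converge uniformly to the
constant $\gamma_\infty$ of the limit patch. System \eqref{eq:sys} involves only
the vertices of the patch. So Proposition~\ref{pr:rigid} applies with the limit
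boundary positions. The proof of Lemma~\ref{lem:modes} works triangle by triangle,
and it applies too. Thus $\gamma_\infty>0$ almost surely, and
$\operatorname{Prob}(\gamma_\infty\le\varepsilon)<\eta$ for a small
$\varepsilon>0$. This contradicts the choice of the $o_j$, and proves
\eqref{eq:prob}.

The event $\{\gamma_o<\varepsilon\}$ depends only on the $\xi_z$ with
$z\in B_R(o)$. It shares variables with at most $d=\lceil C_0(2R)^m\rceil$ other
such events. Take $\eta=1/(\mathrm e(d+1))$ in \eqref{eq:prob}, set
$\gamma_*=\varepsilon$, and apply the Local Lemma.
\end{proof}

\subsection{An interpolation operator for stresses}

From now on we work on a perturbed mesh with $\gamma>0$. Note that
$\gamma\le\sqrt2$.

\begin{lem}\label{lem:inverse}
There is a linear map $g\mapsto\bp$ from $Q_h$ to $\Phi_h$ such that $\dv\bp=g$ and
$|\bp|_1\lesssim\gamma^{-1}\|g\|_0$.
\end{lem}

\begin{proof}
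Write $g$ as the divergence of an $H^1$ field, and apply the classical Fortin
operator of the $\mathcal P_2$--$\mathcal P_0$ pair \cite{BBF}. This gives
$\bp_0\in\Phi_h$ with $P_0\dv\bp_0=P_0g$ and $|\bp_0|_1\lesssim\|g\|_0$.

For each triangle $T$, let $g_T$ be the restriction of $g-\dv\bp_0$ to $T$,
extended by zero, and pick a vertex $o$ of $T$. Since $g_T$ has zero mean and
$T\subset D(S_o)$, we have $g_T\in Q_o$. By the definition of $\gamma_o$, there is
$\bp_T\in\Phi(S_o)$, depending linearly on $g_T$, with $\dv\bp_T=g_T$ and
$|\bp_T|_1\le\gamma^{-1}\|g_T\|_0$. The supports of the $\bp_T$ have bounded
overlap, by Proposition~\ref{pr:core} and $\mathbf{(A2)}$. So
$\bp=\bp_0+\sum_T\bp_T$ has the required properties.
\end{proof}

Let $\Bh$ be the lowest order Brezzi--Douglas--Marini interpolant, applied to each
row of a tensor. It maps $H^1(\Omega)^{2\times2}$ into the piecewise linear fields
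in $H(\bdiv;\Omega)$, and it satisfies \cite{BBF}
\[
\bdiv\Bh\bt=P_0\bdiv\bt,\qquad
\|\bt-\Bh\bt\|_0\lesssim h^r|\bt|_r\quad(r=1,2).
\]
Set $\as\bt=\tau_{12}-\tau_{21}$, and let $\bcurl\bp$ be the tensor with rows
$(\partial_2\phi_i,-\partial_1\phi_i)$. For $\bp\in\Phi_h$, this tensor is
piecewise linear and divergence-free, and $\as\bcurl\bp=-\dv\bp$. We define
\[
\Ih\bt=\Bh\bt+\bcurl\bp,
\]
where $\bp$ is given by Lemma~\ref{lem:inverse} with $g=\as\Bh\bt$.

\begin{prop}\label{pr:interp}
For every $\bt\in H^1(\Omega)^{2\times2}$ we have
\[
\Ih\bt\in\Sigma_h,\qquad \bdiv\Ih\bt=P_0\bdiv\bt,\qquad
\|\Ih\bt\|_\Sigma\lesssim\gamma^{-1}\|\bt\|_1 .
\]
If $\bt$ is symmetric and belongs to $H^r$, with $r=1$ or $r=2$, then
$\|\bt-\Ih\bt\|_0\lesssim\gamma^{-1}h^r|\bt|_r$.
\end{prop}

\begin{proof}
By construction $\as\Ih\bt=0$, and the first three claims follow from
Lemma~\ref{lem:inverse}. If $\bt$ is symmetric, then $g=\as(\Bh\bt-\bt)$. Hence
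$|\bp|_1\lesssim\gamma^{-1}\|\bt-\Bh\bt\|_0$, which gives the last claim.
\end{proof}

\begin{remark}
Lemma~\ref{lem:inverse} also shows that $\as$ maps the Brezzi--Douglas--Marini
tensors onto $Q_h$. Hence $\dim\Sigma_h$ is four times the number of edges minus
three times the number of triangles. This amounts to two unknowns per interior edge
and three per boundary edge.
\end{remark}

\subsection{Error estimates}

We can now prove the main result.

\begin{thm}\label{th:main}
Let $\Th$ satisfy $\mathbf{(A1)}$--$\mathbf{(A3)}$, and let $0<\delta\le\delta_0$.
Problem \eqref{eq:disc} is uniquely solvable on almost every $\delta$-perturbation
of $\Th$. Moreover, there is a $\delta$-perturbation, which can be found at linear
expected cost, on which
\begin{equation}\label{eq:infsup}
\sup_{\bt_h\in\Sigma_h}\frac{(\bdiv\bt_h,\bv_h)}{\|\bt_h\|_\Sigma}
\ge C_\delta^{-1}\|\bv_h\|_0\qquad\forall\bv_h\in U_h .
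\end{equation}
On this mesh $\bdiv\bs_h=-P_0\bff$. If $\bs\in H^r(\Omega)^{2\times2}$ with $r=1$
or $r=2$, then
\begin{equation}\label{eq:error}
\|\bs-\bs_h\|_0+\|P_0\bu-\bu_h\|_0\le C_\delta\,h^r|\bs|_r,\qquad
\|\bu-\bu_h\|_0\le C_\delta\,\big(h|\bu|_1+h^r|\bs|_r\big).
\end{equation}
The constant $C_\delta$ depends only on $\Omega$, $\mu$, $\theta_0$, $C_0$, $m$ and
$\delta$. In particular, it is independent of $h$ and $\lambda$. The perturbation
does not depend on the load or on the material.
\end{thm}

\begin{proof}
Consider any perturbation with $\gamma>0$. Given $\bv_h\in U_h$, choose row by row
$\bt\in H^1(\Omega)^{2\times2}$ with $\bdiv\bt=\bv_h$ and
$\|\bt\|_1\lesssim\|\bv_h\|_0$. By Proposition~\ref{pr:interp}, $\bt_h=\Ih\bt$
satisfies
\begin{equation}\label{eq:lift}
\bdiv\bt_h=\bv_h,\qquad \|\bt_h\|_\Sigma\lesssim\gamma^{-1}\|\bv_h\|_0 .
\end{equation}
Since $a(\cdot,\cdot)$ is positive definite, \eqref{eq:disc} is uniquely solvable.
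Its second equation gives $\bdiv\bs_h=-P_0\bff$. Subtracting \eqref{eq:disc} from
\eqref{eq:cont}, we get
\begin{equation}\label{eq:erreq}
a(\bs-\bs_h,\bt_h)+(\bdiv\bt_h,P_0\bu-\bu_h)=0\qquad\forall\bt_h\in\Sigma_h .
\end{equation}
Taking the identity tensor $I$ as test function yields
$\int_\Omega\tr(\bs-\bs_h)=0$.

Let $\bs_I=\Ih\bs+cI$, with the constant $c$ chosen so that
$\int_\Omega\tr(\bs-\bs_I)=0$. This choice minimizes $\|\bs-\bs_I\|_0$, so that
$\|\bs-\bs_I\|_0\le\|\bs-\Ih\bs\|_0$. The field $\bt_h=\bs_I-\bs_h$ is
divergence-free, and its trace has zero mean. By \eqref{eq:devdiv} and
\eqref{eq:erreq},
\[
\|\bt_h\|_0^2\lesssim a(\bt_h,\bt_h)=a(\bs_I-\bs,\bt_h)
\lesssim\|\bs-\bs_I\|_0\,\|\bt_h\|_0 .
\]
Proposition~\ref{pr:interp} now gives
$\|\bs-\bs_h\|_0\lesssim\gamma^{-1}h^r|\bs|_r$.

Next, use \eqref{eq:lift} with $\bv_h=P_0\bu-\bu_h$ in \eqref{eq:erreq}. We obtain
\[
\|P_0\bu-\bu_h\|_0\lesssim\gamma^{-1}\|\bs-\bs_h\|_0 .
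\]
Finally, $\|\bu-P_0\bu\|_0\lesssim h|\bu|_1$. All the claims follow from
Proposition~\ref{pr:gamma}.
\end{proof}

\subsection{Two consequences}

The first consequence should be compared with the loss of accuracy found in
\cite{dBH} on the unperturbed three-direction mesh.

\begin{cor}
On the mesh of Theorem~\ref{th:main}, for every $\psi\in H^4(\Omega)$ there is a
$C^1$ piecewise cubic function $\psi_h$ such that
$|\psi-\psi_h|_2\le C_\delta\,h^2|\psi|_4$.
\end{cor}

\begin{proof}
Let $\bt$ be the Airy stress of $\psi$, that is, the cofactor matrix of its
Hessian. By Proposition~\ref{pr:interp}, $\Ih\bt$ is symmetric, piecewise linear
and divergence-free. Since $\Omega$ is simply connected, $\Ih\bt$ is the Airy
stress of some $\psi_h\in H^2(\Omega)$. This function is piecewise cubic, hence
$C^1$, and $|\psi-\psi_h|_2=\|\bt-\Ih\bt\|_0$.
\end{proof}

Arnold and Qin \cite{AQ} proved that the quadratic Scott--Vogelius element is
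stable when every triangle is split at its barycenter. After a perturbation, it is
enough to split the triangles that touch the boundary.

\begin{cor}
Assume $\mathbf{(A1)}$--$\mathbf{(A3)}$ and let $0<\delta\le\delta_0$. There is a
$\delta$-perturbation with the following property. Split at its barycenter each
triangle having a boundary vertex. Then every discontinuous piecewise linear $g$
with zero mean is the divergence of a continuous piecewise quadratic
$\bp\in H^1_0(\Omega)^2$ with $|\bp|_1\le C_\delta\|g\|_0$.
\end{cor}

\begin{proof}
We use the local result of \cite{AQ}. On a split triangle $T$, the divergence maps
the continuous piecewise quadratic fields in $H^1_0(T)^2$ onto the piecewise linear
functions with zero mean.

Replace $\Phi(S_o)$ by the span of these fields, for the split triangles in
$D(S_o)$, and of the fields $\ell_z\ell_w\bc\in\Phi(S_o)$ for which $z$ or $w$ is
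interior. Here $\ell_z$ still refers to the unsplit mesh. All these fields vanish
on $\partial\Omega$. Replace $Q_o$ by the functions on $D(S_o)$ that have zero mean
and are piecewise linear on the split mesh.

Let $\omega\in Q_o$ be orthogonal to the divergences of the new fields. Then
$\omega$ is constant on each split triangle. Define $s$ by \eqref{eq:s} on the
interior edges, and by zero on the boundary edges. Then $s$ vanishes on all the
edges of the split triangles. So \eqref{eq:V} is trivial at the boundary vertices.
The other equations of \eqref{eq:sys} follow as in Lemma~\ref{lem:modes}.

By Proposition~\ref{pr:rigid}, for generic positions we get $s=0$. Then $\omega$ is
constant on $D(S_o)$, and hence zero. The proof of Proposition~\ref{pr:gamma} now
applies without change. So does the proof of Lemma~\ref{lem:inverse}, with $\bp_0$
given by the stability of the $\mathcal P_2$--$\mathcal P_0$ pair in
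$H^1_0(\Omega)^2$ on the unsplit mesh.
\end{proof}

\section{Conclusions}\label{s:conclusions}

In the plane, symmetric conforming stresses of the lowest possible polynomial
degree give a stable, locking-free and second order method. High degrees, split
elements and virtual shape functions can all be replaced by a small displacement of
the vertices, whatever the connectivity, within assumptions
$\mathbf{(A1)}$--$\mathbf{(A3)}$.

The result has limits. The constant $C_\delta$ comes from a compactness argument,
the bound on the patch radius is far from sharp, and we report no numerical
experiments. The practical size of the constants is therefore unknown, although
$\gamma$ can be computed on any given mesh by solving local problems. For a single
random perturbation, without resampling, we have proved solvability but no uniform
bound. Traction boundary conditions and tetrahedral meshes are not covered, and
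they are the natural next steps.

\end{document}
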